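\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,textwidth=145mm,textheight=215mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand{\FA}{\widehat{A}^{0}_{V}}
\newcommand{\DA}{A^{0}_{V}}
\newcommand{\Fn}{\mathrm{F}}
\newcommand{\Dn}{\mathrm{F}'}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

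\title{Fourier algebras and amenability\\ of locally compact groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a second countable, locally compact Hausdorff groupoid with a Haar system is topologically amenable if it is measurewise amenable. This settles a problem left open by Anantharaman-Delaroche and Renault, whose answer was known for countable orbits and for group actions. We deduce versions of the theorems of Leptin, Hulanicki and Lance for all such groupoids. Amenability is equivalent to the existence of a bounded approximate unit in the continuous Fourier algebra, to the equality of the full and reduced $C^{*}$-algebras of all transformation groupoids, and to nuclearity of the reduced $C^{*}$-algebra together with amenability of the isotropy groups. The same method determines the two Fourier algebras that Timmermann obtained from the $C^{*}$-pseudo-multiplicative unitary of the groupoid.
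\end{abstract}

\section{Introduction}

Amenability of a locally compact group can be read off from most of the objects that harmonic analysis attaches to the group. It is equivalent to the existence of almost invariant vectors in the regular representation, to the equality of the full and the reduced group $C^{*}$-algebra \cite{hulanicki}, to the existence of a bounded approximate unit in the Fourier algebra \cite{eymard,leptin}, and, for discrete groups, to nuclearity of the reduced $C^{*}$-algebra \cite{lance}.

For a locally compact groupoid, the notion splits in two \cite{ren80,adr}. \emph{Topological amenability} asks for continuous, almost invariant sections of the regular representation. This is the hypothesis of Tu's theorems on the Baum--Connes conjecture and the universal coefficient theorem \cite{tu}. \emph{Measurewise amenability} asks only for measurable sections, separately for each quasi-invariant measure. This is what operator-algebraic assumptions such as nuclearity deliver. The first property implies the second. Anantharaman-Delaroche and Renault proved the converse for groupoids with countable orbits \cite[Theorem 3.3.7]{adr} and left the general case open. Renault later showed that Borel sections suffice, provided that a single sequence of them works at every point \cite{ren15}. Transformation groupoids of locally compact groups were settled by Buss, Echterhoff and Willett \cite{bew}, building on work of Bearden and Crann \cite{bc}. To our knowledge, the general problem has remained open.

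The same gap between the measurable and the continuous setting appears for Fourier algebras. Measurable versions were studied by Vallin, Renault, Ramsay and Walter \cite{vallin,ren97,rw}, and a continuous one by Paterson \cite{paterson}. In his extension of the theory of Baaj and Skandalis \cite{bs} to quantum groupoids, Timmermann \cite{tim} associates to a groupoid $G$ a $C^{*}$-pseudo-multiplicative unitary $V$, and to this unitary a Fourier algebra $\FA\subseteq C_{0}(G)$ and a dual Fourier algebra $\DA\subseteq C^{*}_{r}(G)$. He finds a contraction from $\FA$ to Paterson's algebra, but leaves the determination of both algebras open \cite[\S 3.5]{tim}.

In this article, we close both gaps for all second countable, locally compact Hausdorff groupoids $G$ with a Haar system. Our main result is that \emph{measurewise amenability implies topological amenability} (Theorem \ref{thm:main}). We then show that each of the following conditions is equivalent to amenability (Theorem \ref{thm:char}): the algebra $\FA$ has a bounded approximate unit; $C^{*}(G\ltimes Y)=C^{*}_{r}(G\ltimes Y)$ for all $G$-spaces $Y$; the algebra $C^{*}_{r}(G)$ is nuclear and all isotropy groups are amenable. Finally, we prove that the norm of $\FA$ is the supremum of Renault's measurable Fourier--Stieltjes norms, so that $\FA$ coincides isometrically with Paterson's algebra (Theorem \ref{thm:fourier}), and that $\DA$ is the completion of $C_{c}(G)$ for the norm $f\mapsto\|\,|f|\,\|_{C^{*}(G)}$ (Theorem \ref{thm:dual}). We do not treat general $C^{*}$-pseudo-multiplicative unitaries or non-Hausdorff groupoids.

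Our method is related to earlier work as follows. As in \cite{adr,ren15}, the Hahn--Banach theorem reduces a uniform approximation problem to a problem in mean, with respect to an arbitrary measure on $G$. If the orbits are countable, such a measure is absolutely continuous with respect to one that comes from a quasi-invariant measure. In general it is not. We show that it becomes so after convolution on both sides, and that this convolution preserves the approximation problem. Regularization by convolution is a classical device, and it is used for other purposes in the works just cited.

\paragraph{Organization}
Section \ref{sec:coeff} recalls representations and Fourier algebras of groupoids and establishes the smoothing procedure. Section \ref{sec:main} proves the main theorem. Section \ref{sec:char} contains the three characterizations of amenability, and Section \ref{sec:norms} computes the norms of the two Fourier algebras.

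\paragraph{Terminology and notation}
Throughout, $G$ is a second countable, locally compact Hausdorff groupoid with unit space $X$, range and source maps $r,s$, and left Haar system $(\lambda^{u})_{u\in X}$. We put $G^{u}=r^{-1}(u)$ and $G^{u}_{u}=G^{u}\cap s^{-1}(u)$. Convolution and involution are given by
\[
(f*g)(y)=\int f(x)g(x^{-1}y)\dd\lambda^{r(y)}(x),\qquad f^{*}(x)=\overline{f(x^{-1})}.
\]
The image of a measure $m$ on $G$ under inversion is denoted by $m^{-1}$, and $\lambda_{u}:=(\lambda^{u})^{-1}$. For a finite measure $\kappa$ on $X$, we let $\kappa\circ\lambda:=\int\lambda^{u}\dd\kappa(u)$.

A \emph{quasi-invariant measure} is a probability measure $\mu$ on $X$ such that $\nu:=\mu\circ\lambda$ is equivalent to $\nu^{-1}$. We then put $D:=\mathrm{d}\nu/\mathrm{d}\nu^{-1}$. The symbols $\nu$ and $D$ always refer to the measure $\mu$ at hand. Inner products are linear in the second variable, and $X^{+}$ is the one-point compactification of $X$.

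We use the Hahn--Banach theorem in the following form.

\begin{lemma}\label{lem:minimax}
Let $K$ be a compact metrizable space, $\cC\subseteq C(K,\R)$ a non-empty convex set and $c\in\R$. If $\max h\geq c$ for all $h\in\cC$, then there is a probability measure $m$ on $K$ with $\int h\dd m\geq c$ for all $h\in\cC$.
\end{lemma}
\begin{proof}
Separate $\cC$ from the open convex set $\{h\mid\max h<c\}$ by a non-zero functional that is bounded above on the latter set. This functional is positive. Normalize it.
\end{proof}

\section{Coefficients of representations and their smoothing}\label{sec:coeff}

On a locally compact group, convolution with a continuous probability density makes every finite measure absolutely continuous with respect to Haar measure. A groupoid has many quasi-invariant measure classes, and usually none of them dominates all the others. We shall see that the statement survives if the class is allowed to depend on the given measure.

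\subsection{Representations of the groupoid}

A \emph{representation} $\pi$ of $G$ consists of a Borel field $(\cH_{u})_{u\in X}$ of separable Hilbert spaces and a Borel family of unitaries $\pi_{x}\colon\cH_{s(x)}\to\cH_{r(x)}$ with $\pi_{xy}=\pi_{x}\pi_{y}$. By a \emph{section}, we mean a Borel section $u\mapsto\xi^{u}$ with $\|\xi\|:=\sup_{u}\|\xi^{u}\|<\infty$. The \emph{coefficient} of two sections is the function
\[
(\xi,\eta)(x):=\langle\xi^{r(x)}|\pi_{x}\eta^{s(x)}\rangle .
\]
The \emph{trivial representation} $T$ acts on the constant field $\C$. The \emph{regular representation} $L$ acts on the spaces $L^{2}(G^{u},\lambda^{u})$ by $(L_{x}\zeta)(y)=\zeta(x^{-1}y)$. Sections of $L$ are given by Borel functions on $G$, and sections of its countable multiple $L\otimes1$ by sequences $\xi=(\xi_{n})_{n}$ of such functions. For these,
\[
(\xi,\eta)(x)=\sum_{n}\int\overline{\xi_{n}(y)}\,\eta_{n}(x^{-1}y)\dd\lambda^{r(x)}(y).
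\]
The function $|\xi|:=(\sum_{n}|\xi_{n}|^{2})^{1/2}$ is a section of $L$ with the same norm as $\xi$, and by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:abs}
|(\xi,\xi)|\leq(|\xi|,|\xi|)\leq\|\xi\|^{2}.
\end{equation}

Let $\cB$ be the $*$-algebra of formal sums $h+f$, where $h$ is a bounded Borel function on $X$ and $f$ is a bounded Borel function on $G$ that vanishes outside a compact set. Functions on $X$ are multiplied pointwise, functions on $G$ are convolved, and $h*f=(h\circ r)f$, $f*h=f\,(h\circ s)$. Given a quasi-invariant measure $\mu$, a representation $\pi$ integrates to a $*$-representation $\pi_{\mu}$ of $\cB$ on $\int^{\oplus}\cH_{u}\dd\mu(u)$, where
\begin{equation}\label{eq:integrated}
\langle\xi|\pi_{\mu}(h+f)\eta\rangle=\int_{X}h\cdot(\xi,\eta)\dd\mu+\int_{G}f\cdot(\xi,\eta)\,D^{-1/2}\dd\nu .
\end{equation}
When $\mu$ is fixed, we allow $\pi$ to be defined only over a $\mu$-conull subset of $X$. In particular, $T_{\mu}$ acts on $L^{2}(X,\mu)$ and $L_{\mu}$ acts on $L^{2}(G,\nu)$. We shall use three standard facts.
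\begin{itemize}
\item[(F1)] Each $\pi_{\mu}$ gives a nondegenerate representation of $C^{*}(G)$, and $\|f\|_{C^{*}(G)}=\sup_{\pi,\mu}\|\pi_{\mu}(f)\|$ for all $f\in C_{c}(G)$ \cite{ren87}.
\item[(F2)] We have $\|L_{\mu}(f)\|\leq\|f\|_{C^{*}_{r}(G)}$, with equality if $\mu$ has full support \cite[\S 6.1]{adr}.
\item[(F3)] The von Neumann algebra $L_{\mu}(C_{c}(G))''$ is the commutant of the right convolution operators $\zeta\mapsto\zeta*k$ on $L^{2}(G,\nu)$, where $k\in C_{c}(G)$ \cite{hahn}, \cite[\S II.1]{ren80}.
\end{itemize}

\subsection{The Fourier algebras of the unitary of a groupoid}\label{sub:fourier}

Let $E$ and $\widehat E$ be the completions of the space of finite sequences in $C_{c}(G)$ for the norms given by
\[
\|\xi\|^{2}=\sup_{u}\sum_{n}\int|\xi_{n}|^{2}\dd\lambda^{u}\qquad\text{and}\qquad\|\eta\|^{2}=\sup_{u}\sum_{n}\int|\eta_{n}|^{2}\dd\lambda_{u},
\]
respectively. Thus $E$ consists of the continuous sections of $L\otimes1$ that vanish at infinity.

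By \cite[\S\S 3.4, 3.5]{tim}, the \emph{Fourier algebra} of the $C^{*}$-pseudo-multiplicative unitary $V$ of $G$ is
\[
\FA=\{(\xi,\eta)\mid\xi,\eta\in E\},\qquad\|\phi\|_{\Fn}=\inf\{\|\xi\|\|\eta\|\mid\phi=(\xi,\eta)\}.
\]
It is a Banach algebra under pointwise multiplication, it is dense in $C_{0}(G)$, and $\|\phi\|_{\infty}\leq\|\phi\|_{\Fn}$. The compactly supported functions $(a,b)$, where $a,b\in C_{c}(G)$, span a dense subspace.

To describe the \emph{dual Fourier algebra}, fix a quasi-invariant measure $\mu_{0}$ with full support. The map $(\xi,\eta)\mapsto L_{\mu_{0}}(\sum_{n}\overline{\xi_{n}}\eta_{n})$ on finite sequences extends to a contractive sesquilinear map $(\xi,\eta)\mapsto a_{\xi,\eta}$ from $E\times\widehat E$ to $L_{\mu_{0}}(C^{*}_{r}(G))$. Its image is the Banach algebra $\DA$, with norm $\|a\|_{\Dn}=\inf\{\|\xi\|\|\eta\|\mid a=a_{\xi,\eta}\}$.

A representation is \emph{continuous} if it acts continuously on the fibers of a countably generated Hilbert $C_{0}(X)$-module; see \cite[\S 4.6]{tim}. The coefficients of bounded continuous sections of continuous representations form Paterson's Fourier--Stieltjes algebra $B(G)$, with norm $\|\phi\|_{B}=\inf\|\theta\|\|\theta'\|$, where the infimum runs over all ways of writing $\phi=(\theta,\theta')$ \cite{paterson}. Countable generation is no restriction here, because $G$ is second countable.

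We need Fell's absorption principle in the following explicit form. Let $\pi$ be continuous. Kasparov's stabilization theorem provides bounded continuous sections $e_{n}$ such that $\zeta\mapsto(\langle e_{n}^{u}|\zeta\rangle)_{n}$ is an isometry $\cH_{u}\to\ell^{2}$ for each $u$. Let $y\mapsto\Theta(y)\in\cH_{s(y)}$ be continuous with compact support in $G$. By Dini's theorem, the functions $y\mapsto\langle e_{n}^{s(y)}|\Theta(y)\rangle$ form an element $[\Theta]\in E$, and
\begin{equation}\label{eq:fell1}
([\Theta],[\Theta'])(x)=\int\langle\Theta(y)|\Theta'(x^{-1}y)\rangle\dd\lambda^{r(x)}(y).
\end{equation}
For $a\in C_{c}(G)$ and a bounded continuous section $\theta$, put $(a\cdot\theta)(y):=a(y)\pi_{y}^{*}\theta^{r(y)}$. Then \eqref{eq:fell1} gives
\begin{equation}\label{eq:fell2}
([a\cdot\theta],[b\cdot\theta'])=(a,b)\,(\theta,\theta'),\qquad\|[a\cdot\theta]^{u}\|=\|a^{u}\|\,\|\theta^{u}\| .
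\end{equation}

Let us call $p\in C_{c}(G)$ a \emph{kernel} if $p\geq0$ and $\lambda^{u}(p)\leq1$ for all $u\in X$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $K\subseteq X$ is compact and $U\subseteq G$ is an open set containing $K$, there is a kernel $p$ supported in $U$ with $\lambda^{u}(p)=1$ for all $u\in K$.
\item For each compact set $K\subseteq G$, some $\psi\in\FA$ equals $1$ on $K$.
\item $\FA$ is an ideal in $B(G)$ and contains $B(G)\cap C_{c}(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
i) Choose $q\in C_{c}(U)^{+}$ strictly positive on $K$. Then $c:=\min_{u\in K}\lambda^{u}(q)>0$, and we put $p(x)=q(x)/\max(c,\lambda^{r(x)}(q))$.

ii) Take a kernel $p$ with $\lambda^{u}(p)=1$ on $s(K)$, and $a\in C_{c}(G)$ equal to $1$ on $K\cdot\supp p$. Then $(a,p)(x)=\int\overline{a(xw)}p(w)\dd\lambda^{s(x)}(w)=1$ for $x\in K$.

iii) By \eqref{eq:fell2}, we have $\|\chi\phi\|_{\Fn}\leq\|\chi\|_{B}\|\xi\|\|\eta\|$ if $\chi\in B(G)$ and $\phi=(\xi,\eta)$ for finite sequences $\xi,\eta$ in $C_{c}(G)$. The first claim follows by completeness, and the second one from ii).
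\end{proof}

\subsection{Saturation of measures and smoothing of coefficients}

We say that a quasi-invariant measure $\mu$ \emph{saturates} a finite measure $\kappa$ on $X$ if $(\kappa\circ\lambda)(s^{-1}(Z))=0$ for every $\mu$-null set $Z$. This does not imply $\kappa\ll\mu$. The next lemma is due to Renault \cite[\S I.3]{ren80}.

\begin{lemma}\label{lem:saturation}
Any finite family of finite measures on $X$ is saturated by some quasi-invariant measure.
\end{lemma}
\begin{proof}
Let $\kappa\neq0$ be a finite measure that dominates the family, and let $\mu$ be the image under $s$ of a probability measure equivalent to $\kappa\circ\lambda$. A Borel set $N\subseteq G$ is $\nu$-null if and only if $\lambda^{s(z)}(N)=0$ for $(\kappa\circ\lambda)$-almost all $z$. By left invariance, this says that for $\kappa$-almost all $u$, we have $z^{-1}w\notin N$ for $(\lambda^{u}\times\lambda^{u})$-almost all $(z,w)$. The last condition is unchanged if $N$ is replaced by $N^{-1}$. So $\mu$ is quasi-invariant.
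\end{proof}

Given a kernel $p$ and a bounded Borel function $\phi$ on $G$, define
\[
(S_{p}\phi)(x):=\iint p(z)\,p(w)\,\phi(z^{-1}xw)\dd\lambda^{r(x)}(z)\dd\lambda^{s(x)}(w).
\]
For a finite measure $m$ on $G$, let $m_{p}$ be the finite measure with $\int\phi\dd m_{p}=\int S_{p}\phi\dd m$. For a finite measure $\kappa$ on $X$, let $\kappa p$ be the image of $p\cdot(\kappa\circ\lambda)$ under $s$, and put $\|\xi\|_{\kappa}^{2}:=\int\|\xi^{u}\|^{2}\dd\kappa(u)$.

\begin{proposition}\label{prop:smooth}
\begin{enumerate}
\item For each kernel $p$, termwise convolution $\xi\mapsto p*\xi$ extends to a contraction of $E$, and for all $\xi,\eta\in E$ and all $\kappa$,
\[
\|p*\xi\|_{\kappa}\leq\|\xi\|_{\kappa p},\qquad(p*\xi,p*\eta)=S_{p}(\xi,\eta).
\]
\item For each $\phi\in\FA$ and $\varepsilon>0$, there is a kernel $p$ with $\|S_{p}\phi-\phi\|_{\Fn}<\varepsilon$.
\item If $m$ is a finite measure on $G$ and $\mu$ saturates $r_{*}m$, then $m_{p}\ll\nu$ for every kernel $p$.
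\end{enumerate}
\end{proposition}
\begin{proof}
i) We have $(p*\xi)^{u}=\int p(z)L_{z}\xi^{s(z)}\dd\lambda^{u}(z)$, where $L_{z}$ acts termwise. Since $\lambda^{u}(p)\leq1$, this implies $\|(p*\xi)^{u}\|^{2}\leq\int p(z)\|\xi^{s(z)}\|^{2}\dd\lambda^{u}(z)$, which proves both estimates. The identity follows from
$\langle L_{z}\xi^{s(z)}|L_{x}L_{w}\eta^{s(w)}\rangle=(\xi,\eta)(z^{-1}xw)$.

ii) Write $\phi=(\xi,\eta)$ and let $\delta>0$. The function $z\mapsto\|L_{z}\xi^{s(z)}-\xi^{r(z)}\|$ is continuous and vanishes on $X$. Let $U$ be the open set where this function and its analogue for $\eta$ are less than $\delta$. Let $K\subseteq X$ be a compact set outside which $\|\xi^{u}\|,\|\eta^{u}\|<\delta$. For $p$ as in Lemma \ref{lem:basic} i), we get $\|(p*\xi)^{u}-\lambda^{u}(p)\xi^{u}\|\leq\delta$ for all $u$, and hence $\|p*\xi-\xi\|\leq2\delta$. The same holds for $\eta$. Now use i).

iii) Let $N\subseteq G$ be a $\nu$-null Borel set. Then $Z:=\{v\mid\lambda^{v}(N)>0\}$ is $\mu$-null. Hence, for $m$-almost all $x$ and $\lambda^{r(x)}$-almost all $z$, we have $s(z)\notin Z$. For such $x$ and $z$, left invariance under the element $z^{-1}x$ gives
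\[
\lambda^{s(x)}(\{w\mid z^{-1}xw\in N\})=\lambda^{s(z)}(N)=0 .
\]
So $S_{p}1_{N}=0$ holds $m$-almost everywhere, that is, $m_{p}(N)=0$.
\end{proof}

\section{Measurewise and topological amenability}\label{sec:main}

A locally compact group is amenable if and only if the constant function $1$ is a limit of coefficients $(\xi,\xi)$ of unit vectors in the regular representation. It does not matter whether the limit is taken almost everywhere or uniformly on compact sets. For groupoids, the two readings lead to the following notions.

\begin{definition}\label{def:amen}
\begin{enumerate}
\item $G$ is \emph{topologically amenable} if there is a sequence of functions $\xi_{j}\in C_{c}(G)$ with $\|\xi_{j}\|\leq1$ and $(\xi_{j},\xi_{j})\to1$ uniformly on compact sets.
\item A quasi-invariant measure $\mu$ is \emph{amenable} if there is a sequence of sections $\xi_{j}$ of $L$ with $\|\xi_{j}\|\leq1$ and $(\xi_{j},\xi_{j})\to1$ $\nu$-almost everywhere.
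\item $G$ is \emph{measurewise amenable} if all quasi-invariant measures are amenable.
\end{enumerate}
\end{definition}

These are the notions of \cite{adr}; see Propositions 2.2.13 and 3.2.14 there. The functions $|\xi_{j}|^{2}$ satisfy the corresponding Reiter conditions. By \eqref{eq:abs}, we may always assume $\xi_{j}\geq0$. In ii), convergence in measure on compact sets is enough, since we may pass to a subsequence.

\begin{theorem}\label{thm:main}
The groupoid $G$ is topologically amenable if and only if it is measurewise amenable.
\end{theorem}
\begin{proof}
One implication is clear. Suppose that $G$ is not topologically amenable. We construct a quasi-invariant measure that is not amenable.

Let $\cP$ be the set of finite sequences $\xi$ in $C_{c}(G)^{+}$ with $\|\xi\|\leq1$. If $\xi\in\cP$, then $|\xi|\in C_{c}(G)$. So by \eqref{eq:abs} and the assumption, there are a compact set $K\subseteq G$ and $\varepsilon>0$ with
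\[
\max_{K}\big(1-(\xi,\xi)\big)\geq\varepsilon\qquad\text{for all }\xi\in\cP .
\]
The functions $(\xi,\xi)$, where $\xi\in\cP$, form a convex set, as one sees by concatenating $t^{1/2}\xi$ and $(1-t)^{1/2}\xi'$. Lemma \ref{lem:minimax} therefore yields a probability measure $m$ on $K$ with $\int(\xi,\xi)\dd m\leq1-\varepsilon$ for all $\xi\in\cP$.

Choose a kernel $p$ with $\lambda^{u}(p)=1$ on $r(K)\cup s(K)$. Then $m_{p}$ is a probability measure. Since $p*\cP\subseteq\cP$, Proposition \ref{prop:smooth} i) gives
\begin{equation}\label{eq:obstruction}
\int(\xi,\xi)\dd m_{p}=\int(p*\xi,p*\xi)\dd m\leq1-\varepsilon\qquad\text{for all }\xi\in\cP .
\end{equation}

We extend this bound to every section $\zeta\geq0$ of $L$ with $\|\zeta\|\leq1$. Let $\kappa:=r_{*}m_{p}+s_{*}m_{p}$. Choose $q_{j}\in C_{c}(G)^{+}$ converging to $\zeta$ in $L^{2}(G,\kappa\circ\lambda)$, and put
\[
\xi_{j}(y):=q_{j}(y)/\max(1,\|q_{j}^{r(y)}\|).
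\]
Then $\xi_{j}\in\cP$. The radial projection onto the unit ball of a Hilbert space does not increase distances, so $\|\xi_{j}^{u}-\zeta^{u}\|\leq\|q_{j}^{u}-\zeta^{u}\|$ for all $u$. Consequently,
\[
\int|(\xi_{j},\xi_{j})-(\zeta,\zeta)|\dd m_{p}\leq\int\|\xi_{j}^{u}-\zeta^{u}\|\dd\kappa(u)\to0,
\]
and \eqref{eq:obstruction} implies $\int(\zeta,\zeta)\dd m_{p}\leq1-\varepsilon$.

Finally, let $\mu$ saturate $r_{*}m$. Then $m_{p}\ll\nu$ by Proposition \ref{prop:smooth} iii). If $\mu$ were amenable, dominated convergence would give sections $\zeta_{j}$ as above with $\int(\zeta_{j},\zeta_{j})\dd m_{p}\to1$. So $\mu$ is not amenable.
\end{proof}

From now on, we simply call $G$ \emph{amenable} if it has these properties.

\section{The theorems of Leptin, Hulanicki and Lance for groupoids}\label{sec:char}

The classical proofs of these three theorems produce almost invariant vectors by Hilbert space methods. For a groupoid, such methods yield only measurable sections. By Theorem \ref{thm:main}, that is enough.

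In this section, a \emph{$G$-space} is a second countable, locally compact Hausdorff space $Y$ with a continuous action of $G$ along a map $t\colon Y\to X$. The groupoid $G\ltimes Y$ consists of the pairs $(y,x)$ with $t(y)=r(x)$. Such a pair has range $y$ and source $x^{-1}y$, and the Haar system is given by the measures $\delta_{y}\times\lambda^{t(y)}$.

\begin{theorem}\label{thm:char}
The following conditions are equivalent:
\begin{enumerate}
\item $G$ is amenable;
\item the Fourier algebra $\FA$ has a bounded approximate unit;
\item $C^{*}(G\ltimes Y)=C^{*}_{r}(G\ltimes Y)$ for every $G$-space $Y$;
\item $C^{*}_{r}(G)$ is nuclear and all isotropy groups $G^{u}_{u}$ are amenable.
\end{enumerate}
\end{theorem}

It is known that i) implies iii) and iv). Topological amenability passes to $G\ltimes Y$ and to the closed subgroupoids $G^{u}_{u}$, and an amenable groupoid has equal and nuclear full and reduced $C^{*}$-algebras \cite[Chapters 2, 5, 6]{adr}. The remaining implications are proved below.

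\begin{remark}
In iii), the space $Y=X$ does not suffice, by an example of Willett \cite{willett}. In iv), the condition on the isotropy cannot be dropped, as the group $\mathrm{SL}_{2}(\R)$ shows. For group actions, a characterization of the same kind as iii) appears in \cite{bew}. For discrete isotropy groups, it was known that nuclearity implies measurewise amenability \cite[Corollary 6.2.14]{adr}. Approximate units in the measurable Fourier algebra are discussed in \cite{vallin,ren97}.
\end{remark}

\subsection{A norm criterion for amenable measures}

The following is a form of the weak containment criterion in \cite[\S 6.1]{adr}. It is essential that $h$ runs through Borel functions.

\begin{lemma}\label{lem:kesten}
Let $\mu$ be quasi-invariant. Assume that $\|T_{\mu}(h+f)\|\leq\|L_{\mu}(h+f)\|$ for all bounded Borel functions $h\colon X\to\R$ and all $f=f^{*}\in C_{c}(G)$. Then $\mu$ is amenable.
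\end{lemma}
\begin{proof}
Fix $f=f^{*}\in C_{c}(G)^{+}$. As $\zeta$ runs through the unit vectors of $L^{2}(G,\nu)\otimes\ell^{2}$, the pairs
\[
\big(u\mapsto\|\zeta^{u}\|^{2},\ \langle\zeta|(L_{\mu}(f)\otimes1)\zeta\rangle\big)
\]
form a convex subset of $L^{1}(X,\mu;\R)\oplus\R$. Its closure contains $(1,\langle1|T_{\mu}(f)1\rangle)$. Otherwise, separation would give $h$ and $c\in\R$ such that
\[
\langle1|T_{\mu}(h+cf)1\rangle>\sup_{\zeta}\,\langle\zeta|(L_{\mu}(h+cf)\otimes1)\zeta\rangle .
\]
After adding a constant to $h$, the operator $L_{\mu}(h+cf)$ is positive and the right-hand side is its norm. This contradicts the assumption.

Choose $\zeta_{j}$ whose pairs converge to this point. Define $\theta_{j}^{u}:=\zeta_{j}^{u}/\|\zeta_{j}^{u}\|$, with $\theta_{j}^{u}:=0$ where the quotient is undefined. Then
\[
\|\theta_{j}-\zeta_{j}\|_{\mu}^{2}\leq\int\big|1-\|\zeta_{j}^{u}\|^{2}\big|\dd\mu(u)\to0 ,
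\]
so $\langle\theta_{j}|(L_{\mu}(f)\otimes1)\theta_{j}\rangle\to\langle1|T_{\mu}(f)1\rangle$. By \eqref{eq:abs} and \eqref{eq:integrated}, the sections $\xi_{j}:=|\theta_{j}|$ satisfy $\|\xi_{j}\|\leq1$ and
\[
\int f\cdot\big(1-(\xi_{j},\xi_{j})\big)D^{-1/2}\dd\nu\to0 ,
\]
where the integrand is non-negative. We can take $f\geq1$ on any given compact set, so a diagonal argument finishes the proof.
\end{proof}

\subsection{Approximate units in the Fourier algebra}

\begin{proof}[Proof of Theorem \ref{thm:char}, i)$\Rightarrow$ii)]
Let $\xi_{j}$ be as in Definition \ref{def:amen} i) and put $\phi_{j}:=(\xi_{j},\xi_{j})$, so that $\|\phi_{j}\|_{\Fn}\leq1$. It suffices to show that $\phi_{j}\,(a,b)\to(a,b)$ in $\FA$ for all $a,b\in C_{c}(G)$.

We apply \eqref{eq:fell1} and \eqref{eq:fell2} with $\pi=L$. They give $\phi_{j}\,(a,b)=([a\cdot\xi_{j}],[b\cdot\xi_{j}])$. Put
\[
\Theta_{a,j}(y):=a(y)\xi_{j}^{s(y)},\qquad a_{j}(y):=a(y)\|\xi_{j}^{s(y)}\| ,
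\]
and similarly for $b$. Then $([\Theta_{a,j}],[\Theta_{b,j}])=(a_{j},b_{j})$. Since
\[
\|L_{y}^{*}\xi_{j}^{r(y)}-\xi_{j}^{s(y)}\|^{2}\leq2-2\re\phi_{j}(y)\qquad\text{and}\qquad\|\xi_{j}^{u}\|^{2}=\phi_{j}(u),
\]
both $[a\cdot\xi_{j}]-[\Theta_{a,j}]$ and $a_{j}-a$ tend to $0$ in $E$. The same holds for $b$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}, ii)$\Rightarrow$i)]
By Lemma \ref{lem:basic} ii), there are a constant $C$ and a sequence $(\phi_{j})_{j}$ in $\FA$ with $\|\phi_{j}\|_{\Fn}<C$ and $\phi_{j}\to1$ uniformly on compact sets. Let $\mu$ be quasi-invariant, $c=h+f\in\cB$, and let $a,b$ be bounded Borel functions on $X$. Write $\phi_{j}=(\xi,\eta)$ with $\|\xi\|\|\eta\|\leq C$. By \eqref{eq:integrated},
\[
\langle a\xi|(L_{\mu}(c)\otimes1)b\eta\rangle=\int\bar ahb\,\phi_{j}\dd\mu+\int f\phi_{j}\,(\bar a\circ r)(b\circ s)D^{-1/2}\dd\nu .
\]
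The left-hand side is bounded by $C\|L_{\mu}(c)\|\|a\|_{2}\|b\|_{2}$, and the right-hand side converges to $\langle a|T_{\mu}(c)b\rangle$. Hence $\|T_{\mu}(c)\|\leq C\|L_{\mu}(c)\|$ for all $c\in\cB$. Applying this to $(c^{*}c)^{n}$ and taking roots, we can replace $C$ by $1$. Lemma \ref{lem:kesten} and Theorem \ref{thm:main} now show that $G$ is amenable.
\end{proof}

\subsection{Full and reduced $C^{*}$-algebras of transformation groupoids}

To apply Lemma \ref{lem:kesten}, we build a $G$-space on which a given Borel function becomes continuous after smoothing.

\begin{proof}[Proof of Theorem \ref{thm:char}, iii)$\Rightarrow$i)]
Let $\mu$, $h$ and $f$ be as in Lemma \ref{lem:kesten}, and let $C:=\sup|h|$. Denote by $Y$ the set of pairs $(u,\rho)$, where $u\in X$ and $\rho$ is a real Radon measure on $G$ satisfying
\[
|\rho(k)|\leq C\lambda^{u}(|k|)\qquad\text{for all }k\in C_{c}(G).
\]
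We give $Y$ the weakest topology for which $u$ and all $\rho(k)$ are continuous. The defining conditions are closed, so by Tychonoff's theorem the projection $Y\to X$ is proper and $Y$ is locally compact. It is second countable because $C_{c}(G)$ is separable in the inductive limit topology.

For $F\in C_{c}(G\times G)$, the function $(x,(u,\rho))\mapsto\int F(x,z)\dd\rho(z)$ is continuous, as one sees by approximating $F$ by sums of elementary tensors. Together with Tietze's extension theorem, this has two consequences. First, left translation of measures is a continuous action of $G$ on $Y$. Second, for each $p\in C_{c}(G)$, the formula
\[
k_{p}\big((u,\rho),x\big):=\int p(z)\,\overline{p(x^{-1}z)}\dd\rho(z)+(p*f*p^{*})(x)
\]
defines an element $k_{p}\in C_{c}(G\ltimes Y)$.

The map $\iota\colon X\to Y$, $u\mapsto(u,(h\circ s)\lambda^{u})$, is an equivariant Borel section of the projection. Hence $x\mapsto(\iota(r(x)),x)$ identifies $G$, with its Haar system, with the reduction of $G\ltimes Y$ to the invariant Borel set $\iota(X)$. In particular, $\iota_{*}\mu$ is quasi-invariant, and its support $Z\subseteq Y$ is a closed invariant set. Under this identification, $T_{\mu}$ and $L_{\mu}$ become the trivial and the regular representation of $G\ltimes Z$ for the measure $\iota_{*}\mu$, and $k_{p}$ becomes $p*(h+f)*p^{*}$.

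We apply iii) to $Z$, and (F1) and (F2) to $G\ltimes Z$. Since $\iota_{*}\mu$ has full support in $Z$, we get
\[
\|T_{\mu}(p)T_{\mu}(h+f)T_{\mu}(p)^{*}\|\leq\|L_{\mu}(p)L_{\mu}(h+f)L_{\mu}(p)^{*}\|\leq\|p\|_{C^{*}(G)}^{2}\|L_{\mu}(h+f)\| .
\]
Let $p$ run through a self-adjoint, contractive approximate unit of $C^{*}(G)$ contained in $C_{c}(G)$. Then $T_{\mu}(p)\to1$ strongly, and so $\|T_{\mu}(h+f)\|\leq\|L_{\mu}(h+f)\|$. Lemma \ref{lem:kesten} and Theorem \ref{thm:main} complete the proof.
\end{proof}

\subsection{Nuclearity and the orbit equivalence relation}

Let $R:=\{(r(x),s(x))\mid x\in G\}$ be the orbit equivalence relation. Since $G$ is $\sigma$-compact, $R$ is a Borel set and $(r,s)\colon G\to R$ has a Borel section $\sigma$. We use two further known results.
\begin{itemize}
\item[(F4)] There are Borel families of left Haar measures $\beta^{v}$ on $G^{v}_{v}$ and of $\sigma$-finite measures $\alpha^{u}$ on the orbit of $u$ such that $\alpha^{r(x)}=\alpha^{s(x)}$ for all $x\in G$ and
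\[
\int F\dd\lambda^{u}=\iint F(\sigma(u,v)g)\dd\beta^{v}(g)\dd\alpha^{u}(v)
\]
for all Borel functions $F\geq0$. The measures $\delta_{u}\times\alpha^{u}$ form a Borel Haar system on $R$ \cite[\S 1]{ren91}.
\item[(F5)] A measured equivalence relation, with orbits countable or not, is amenable in the sense of Definition \ref{def:amen} ii) if the von Neumann algebra of its regular representation is injective \cite{zimmer,cfw}, \cite[\S 6.2]{adr}.
\end{itemize}
By (F4), a Borel subset of $R$ is null for $\int\delta_{u}\times\alpha^{u}\dd\mu(u)$ if and only if its preimage in $G$ is $\nu$-null. So a quasi-invariant measure $\mu$ for $G$ is quasi-invariant for $R$.

Let $\pi$ be the representation of $G$ on the spaces $\cH_{u}=L^{2}(X,\alpha^{u})$ with $\pi_{x}=\mathrm{id}$ for all $x$. It is the pull-back of the regular representation of $R$, and its sections are given by Borel functions on $R$.

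\begin{lemma}\label{lem:lift}
Assume that all isotropy groups are amenable. Then one can assign to each section $\xi$ of $\pi$ a sequence of sections $\xi_{n}$ of $L$ such that $\|\xi_{n}^{u}\|=\|\xi^{u}\|$ for all $u$ and $n$, and $(\xi_{n},\eta_{n})\to(\xi,\eta)$ pointwise on $G$ for all $\xi,\eta$.
\end{lemma}
\begin{proof}
Choose a sequence $(q_{i})_{i}$ in $C_{c}(G)^{+}$ whose restrictions are dense in the positive cone of $L^{2}(G^{v}_{v},\beta^{v})$ for every $v$. Choose an exhaustion of $G$ by compact sets $K_{n}$. For each $v$ and $n$, amenability of $G^{v}_{v}$ provides an index $i$ such that $q_{i}|_{G^{v}_{v}}\neq0$ and its normalization $k$ in $L^{2}(G^{v}_{v},\beta^{v})$ satisfies
\[
\int_{K_{n}\cap G^{v}_{v}}\Big(1-\int k(g)k(cg)\dd\beta^{v}(g)\Big)\dd\beta^{v}(c)<2^{-n}.
\]
The least such index is a Borel function of $v$. We obtain Borel functions $k_{n}\geq0$ on $\bigcup_{v}G^{v}_{v}$, of norm one on each $G^{v}_{v}$, such that
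\[
\gamma_{n}(c):=\int k_{n}(g)k_{n}(cg)\dd\beta^{v}(g)\to1
\]
for each $v$ and $\beta^{v}$-almost all $c\in G^{v}_{v}$. The elements $c$ for which this holds form a subgroup of $G^{v}_{v}$, because $2-2\gamma_{n}(c)=\|k_{n}(c\,\cdot)-k_{n}\|_{2}^{2}$. This subgroup is conull, so it is all of $G^{v}_{v}$.

Define $\xi_{n}(\sigma(u,v)g):=\xi(u,v)k_{n}(g)$ for $(u,v)\in R$ and $g\in G^{v}_{v}$. By (F4), we have $\|\xi_{n}^{u}\|=\|\xi^{u}\|$ and
\[
(\xi_{n},\eta_{n})(x)=\int\overline{\xi(r(x),v)}\,\eta(s(x),v)\,\gamma_{n}\big(\sigma(s(x),v)^{-1}x^{-1}\sigma(r(x),v)\big)\dd\alpha^{r(x)}(v).
\]
Since $0\leq\gamma_{n}\leq1$, dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}, iv)$\Rightarrow$i)]
Let $\mu$ be quasi-invariant. By Lemma \ref{lem:lift} and \eqref{eq:integrated}, we have $\langle\xi|\pi_{\mu}(f)\eta\rangle=\lim_{n}\langle\xi_{n}|L_{\mu}(f)\eta_{n}\rangle$ for all $f\in C_{c}(G)$, and $\|\xi_{n}\|_{\mu}=\|\xi\|_{\mu}$. So $\|\pi_{\mu}(f)\|\leq\|L_{\mu}(f)\|$, and $\pi_{\mu}$ is a representation of the nuclear $C^{*}$-algebra $C^{*}_{r}(G)$. Therefore $M:=\pi_{\mu}(C_{c}(G))''$ is injective.

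An operator in $M'$ commutes with $C_{0}(X)$ and hence is decomposable. By \eqref{eq:integrated}, $M'$ consists of the decomposable operators $(S_{u})_{u}$ with $S_{r(x)}=S_{s(x)}$ for $\nu$-almost all $x$. The commutant of the regular representation of $(R,\mu)$ has the same description. Thus $M$ is the von Neumann algebra of $(R,\mu)$.

By (F5), there are sections $\zeta_{j}$ of $\pi$ with $\|\zeta_{j}\|\leq1$ and $(\zeta_{j},\zeta_{j})\to1$ $\nu$-almost everywhere. We lift them to sections of $L$ by Lemma \ref{lem:lift} and pass to a diagonal sequence, using convergence in measure. This shows that $\mu$ is amenable. Theorem \ref{thm:main} completes the proof.
\end{proof}

The last proof shows that amenability depends on very little of the topology of $G$.

\begin{corollary}
\begin{enumerate}
\item $G$ is topologically amenable if and only if all isotropy groups are amenable and $(R,\mu)$ is amenable for every quasi-invariant measure $\mu$.
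\item If $C^{*}_{r}(G)$ is nuclear and all isotropy groups are amenable, for example trivial, then $G$ satisfies the Baum--Connes conjecture and $C^{*}_{r}(G)$ satisfies the universal coefficient theorem.
\end{enumerate}
\end{corollary}
\begin{proof}
i) If $G$ is amenable, then Theorem \ref{thm:char} iv) holds, and the preceding proof shows that each $(R,\mu)$ is amenable. The converse is the last paragraph of that proof.

ii) Tu \cite{tu} proves both conclusions for topologically amenable groupoids.
\end{proof}

\section{The norms of the two Fourier algebras}\label{sec:norms}

For a locally compact group, Eymard showed that the Fourier algebra is the closure of the compactly supported functions in the Fourier--Stieltjes algebra \cite{eymard}. The dual Fourier algebra is the convolution algebra of integrable functions. We now obtain the corresponding descriptions for groupoids. In both cases, Lemma \ref{lem:minimax} produces arbitrary measures on $X$, and saturation replaces them by a quasi-invariant one.

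\subsection{The Fourier algebra}

For a quasi-invariant measure $\mu$ and $\phi\in B(G)$, let $\|\phi\|_{B,\mu}$ be the infimum of $\|\theta\|\|\theta'\|$ over all sections $\theta,\theta'$ of representations, not necessarily continuous, with $\phi=(\theta,\theta')$ $\nu$-almost everywhere. This is the norm of $\phi$ in Renault's Fourier--Stieltjes algebra of the measured groupoid $(G,\mu)$ \cite{ren97}.

Paterson's Fourier algebra $A(G)$ is the closed subalgebra of $B(G)$ generated by the coefficients $(\xi,\eta)$, where $\xi,\eta$ are continuous sections of $L$ that vanish at infinity.

\begin{theorem}\label{thm:fourier}
For every $\phi\in\FA$,
\[
\|\phi\|_{\Fn}=\|\phi\|_{B}=\sup_{\mu}\|\phi\|_{B,\mu},
\]
where $\mu$ runs through the quasi-invariant measures. Hence $\FA$ is a closed ideal in $B(G)$. It is the closure of $B(G)\cap C_{c}(G)$ and coincides isometrically with $A(G)$.
\end{theorem}
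\begin{proof}
Clearly, $\sup_{\mu}\|\phi\|_{B,\mu}\leq\|\phi\|_{B}\leq\|\phi\|_{\Fn}$. Once equality is known, the remaining assertions follow from Lemma \ref{lem:basic} iii) and the density of the span of the functions $(a,b)$ with $a,b\in C_{c}(G)$.

Let $\Phi$ be a functional of norm at most one on $\FA$, and let $p$ be a kernel. By Proposition \ref{prop:smooth} ii) and the Hahn--Banach theorem, it suffices to find $\mu$ such that $\Psi:=\Phi\circ S_{p}$ satisfies $|\Psi(\phi)|\leq\|\phi\|_{B,\mu}$.

We begin with the separation argument for Haagerup norms from \cite{ek}. For $\xi,\eta\in E$, consider the function
\[
(u,v)\mapsto\|\xi^{u}\|^{2}+\|\eta^{v}\|^{2}-2\re\Phi((\xi,\eta))
\]
on $X^{+}\times X^{+}$. Its maximum is non-negative, and these functions form a convex set, as one sees by interleaving sequences. Apply Lemma \ref{lem:minimax}, and let $\kappa_{1},\kappa_{2}$ be the restrictions to $X$ of the marginals of the resulting measure. Rescaling $\xi$ and $\eta$, we get $|\Phi((\xi,\eta))|\leq\|\xi\|_{\kappa_{1}}\|\eta\|_{\kappa_{2}}$. By Proposition \ref{prop:smooth} i),
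\begin{equation}\label{eq:haagerup}
|\Psi((\xi,\eta))|\leq\|\xi\|_{\kappa_{1}p}\,\|\eta\|_{\kappa_{2}p}\qquad\text{for all }\xi,\eta\in E .
\end{equation}

Let $\mu$ saturate $\kappa_{1}$ and $\kappa_{2}$. Then $\kappa_{i}p\ll\mu$. After replacing $\mu$ by the normalization of $\mu+\kappa_{1}p+\kappa_{2}p$, we have $\kappa_{i}p=a_{i}^{2}\mu$ with bounded functions $a_{i}\geq0$ and $\|a_{i}\|_{2}\leq1$. Let $a_{i}$ act on $L^{2}(G,\nu)$ as multiplication by $a_{i}\circ r$, and let $P_{i}$ be its support projection. By \eqref{eq:haagerup}, there is a contraction $Q=P_{1}QP_{2}$ on $L^{2}(G,\nu)$ with
\[
\Psi((\xi,\eta))=\sum_{n}\langle a_{1}\xi_{n}|Qa_{2}\eta_{n}\rangle\qquad\text{for all }\xi,\eta\in E .
\]
For $\xi,\eta,k\in C_{c}(G)$, we have $(\xi,\eta*k)=(\xi*k^{*},\eta)$. Right convolution by $k$ commutes with $a_{i}$ and $P_{i}$, and its adjoint is right convolution by $k^{*}$. It therefore commutes with $Q$. By (F3) and Kaplansky's density theorem, $Q$ is a $\sigma$-weak limit of contractions $L_{\mu}(f_{j})$ with $f_{j}\in C_{c}(G)$.

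Write $\phi=(\xi,\eta)$ with $\xi,\eta\in E$. Then $\Psi(\phi)=\lim_{j}\ell(f_{j})$, where
\[
\ell(f):=\sum_{n}\langle a_{1}\xi_{n}|L_{\mu}(f)a_{2}\eta_{n}\rangle=\int f\phi\,(a_{1}\circ r)(a_{2}\circ s)D^{-1/2}\dd\nu .
\]
Suppose that $\phi=(\theta,\theta')$ holds $\nu$-almost everywhere for sections of a representation $\pi$. Then $\ell(f)=\langle a_{1}\theta|\pi_{\mu}(f)a_{2}\theta'\rangle$. So $\ell$ has norm at most $\|\phi\|_{B,\mu}$ as a functional on $C^{*}(G)$. By its definition, $\ell$ factors through the quotient $L_{\mu}(C^{*}(G))$, and it has the same norm there. Hence $|\ell(f_{j})|\leq\|\phi\|_{B,\mu}$ for all $j$, and $|\Psi(\phi)|\leq\|\phi\|_{B,\mu}$.
\end{proof}

\subsection{The dual Fourier algebra}

The next result says that the Schur test with continuous weights is sharp on every groupoid. Recall the measure $\mu_{0}$ fixed in Subsection \ref{sub:fourier}.

\begin{theorem}\label{thm:dual}
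For every $f\in C_{c}(G)$,
\[
\|L_{\mu_{0}}(f)\|_{\Dn}=\sup_{\mu}\|T_{\mu}(|f|)\|=\|\,|f|\,\|_{C^{*}(G)} .
\]
Hence $\DA$ is the completion of the convolution algebra $C_{c}(G)$ for this norm.
\end{theorem}
\begin{proof}
The image of $C_{c}(G)$ is dense in $\DA$ by construction. By \eqref{eq:integrated}, $\|\pi_{\mu}(|f|)\|\leq\|T_{\mu}(|f|)\|$ for every $\pi$, so the second equality follows from (F1). We prove the first one.

\emph{Upper bound.} Let $t$ be a strictly positive continuous function on $\supp f$. Then $f=\bar\xi\eta$ with $\xi,\eta\in C_{c}(G)$ such that $\xi^{2}=t|f|$ and $|\eta|^{2}=|f|/t$. Therefore $\|L_{\mu_{0}}(f)\|_{\Dn}$ is at most the maximum on $X^{+}\times X^{+}$ of
\[
h_{t}(u,v):=\tfrac12\big(\lambda^{u}(t|f|)+\lambda_{v}(|f|/t)\big).
\]
Since $h_{t}$ is convex in $t$, the continuous functions that dominate some $h_{t}$ form a convex set. Lemma \ref{lem:minimax} gives measures $\kappa_{1},\kappa_{2}$ on $X$, of mass at most one, such that
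\[
\|L_{\mu_{0}}(f)\|_{\Dn}\leq\inf_{t}\tfrac12\Big(\int t\dd m_{1}+\int t^{-1}\dd m_{2}\Big),
\]
where $m_{1}=|f|\,(\kappa_{1}\circ\lambda)$ and $m_{2}=|f|\,(\kappa_{2}\circ\lambda)^{-1}$. By Lusin's theorem, the infimum does not change if we admit Borel functions $t$ for which $t$ and $t^{-1}$ are bounded. Minimizing pointwise, we find that it equals the Hellinger integral $\int(\mathrm{d}m_{1}\dd m_{2})^{1/2}$.

Let $\mu$ saturate $\kappa_{1}$ and $\kappa_{2}$. Choose a $\mu$-null set $Z$ outside which $\kappa_{i}=a_{i}^{2}\mu$, where $a_{i}\geq0$ and $\|a_{i}\|_{2}\leq1$. Saturation gives $m_{1}(s^{-1}(Z))=0$ and $m_{2}(r^{-1}(Z))=0$. So the set $r^{-1}(Z)\cup s^{-1}(Z)$ does not contribute to the Hellinger integral. On its complement, $m_{1}=|f|(a_{1}\circ r)^{2}\nu$ and $m_{2}=|f|(a_{2}\circ s)^{2}D^{-1}\nu$. The integral therefore equals
\[
\int|f|\,(a_{1}\circ r)(a_{2}\circ s)D^{-1/2}\dd\nu=\langle a_{1}|T_{\mu}(|f|)a_{2}\rangle\leq\|T_{\mu}(|f|)\| .
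\]

\emph{Lower bound.} Let $L_{\mu_{0}}(f)=a_{\xi,\eta}$ with $\xi\in E$ and $\eta\in\widehat E$. Let $\mu$ be quasi-invariant, let $a,b\in L^{2}(X,\mu)$ be strictly positive unit vectors, and put $\rho:=(a\circ r)(b\circ s)D^{-1/2}\nu$. For finite sequences $\xi',\eta'$ in $C_{c}(G)$, the Cauchy--Schwarz inequality gives
\[
\int\Big|\sum_{n}\overline{\xi'_{n}}\eta'_{n}\Big|\dd\rho\leq\|\xi'\|_{E}\,\|\eta'\|_{\widehat E}.
\]
Approximating $\xi$ and $\eta$ by such sequences, we obtain functions $f_{j}\in C_{c}(G)$ that converge in $L^{1}(G,\rho)$ to some $f_{\infty}$ of norm at most $\|\xi\|\|\eta\|$, and that satisfy $L_{\mu_{0}}(f_{j})\to L_{\mu_{0}}(f)$. By (F2), $L_{\mu}(f_{j})\to L_{\mu}(f)$ as well.

For $\psi\in\FA$, the functional $k\mapsto\int k\psi\dd\rho$ is a matrix coefficient of $L_{\mu}\otimes1$. Hence $\int(f_{\infty}-f)\psi\dd\rho=0$. Since $\FA$ is dense in $C_{0}(G)$, we conclude that $f_{\infty}=f$ in $L^{1}(G,\rho)$. Thus $\langle a|T_{\mu}(|f|)b\rangle\leq\|\xi\|\|\eta\|$. The operator $T_{\mu}(|f|)$ preserves positivity, so strictly positive vectors $a,b$ suffice to compute its norm.
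\end{proof}

\begin{example}
Let $G$ be the pair groupoid on $n$ points, with counting measures. Then $\DA$ is the algebra of $n\times n$ matrices, and the norm of $(f_{ij})$ is the operator norm of $(|f_{ij}|)$. A matrix with one row of ones and all other entries zero has norm $\sqrt n$, whereas its norm $\sup_{u}\lambda^{u}(|f|)$ in $L^{1}(G,\lambda)$ is $n$. This confirms the expectation in \cite[\S 3.5]{tim} that $\DA$ is in general not isometric to $L^{1}(G,\lambda)$ under the natural map.
\end{example}

\end{document}
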